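# Instanton corrections for Hitchin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the character variety of a compact Riemann surface, for any complex reductive group, is obtained near infinity from the regular part of the dual Hitchin fibration by convergent instanton corrections. Specifically, we attach canonical holomorphic Darboux coordinates to every smooth cameral curve. We prove that their jumps obey the Kontsevich–Soibelman support property and wall crossing formula, and that Hitchin's hyperkähler metric is given by the Gaiotto–Moore–Neitzke integral equation for these jumps.

## 1. Introduction

The picture of [SYZ] makes two predictions about a special Lagrangian torus fibration. The mirror should be the dual fibration, reglued by instanton corrections, and the Ricci-flat metric should be the semiflat metric, modified by such corrections. Hitchin fibrations are the basic test case [HT]. For them, the first prediction was made precise by Kontsevich and Soibelman [KS1, KS2, KS3], and the second by Gaiotto, Moore and Neitzke [GMN1, GMN2, GMN3].

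Recent homological mirror theorems for character varieties go around the fibration. Beimler, Hu, Olsen and Shende treat the Painlevé surfaces by finding toric models on both sides [BHOS], and Hu and Shende treat a large class of cluster varieties [HS]. No such models are known for a closed surface of higher genus.

The predictions themselves have been established only in part. In rank two, the wall crossing data were constructed in [BS] for curves with poles and in [Ha] for closed curves. The coordinates on which they act are available when there are poles [GMN2, A]. For special and general linear groups, the Hitchin metric is known to approach the semiflat metric exponentially fast [Fr, Mo], following [MSWW, DN]. The exact formula for the metric has been checked for the Ooguri–Valfa model [T]. We know of no proof of it for a closed curve, in any rank greater than one.

Here we will show that the Hitchin fibration itself supplies toric charts, for every group. Let $C$ be a compact Riemann surface of genus at least two, and $G$ a connected complex reductive group. Let $M$ be a component of the moduli of $G$-Higgs bundles, with Kähler form $\omega$, holomorphic symplectic form $\Omega$, and Hitchin map $h:M\to B$. Let $M_B$ be the character variety, with Goldman form $\varpi$. The monodromy of $A+\zeta^{-1}\varphi+\zeta\varphi^*$ gives maps $\Phi_\zeta:M\to M_B$, and we identify $M$ with $M_B$ by $\Phi_1$.

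Let $B^\circ\subset B$ be the locus of smooth cameral curves. For $b\in B^\circ$ put
$$T_b=h^{-1}(b),\qquad \Gamma=H^1(T_b,\mathbb Z),\qquad \mathbb T=\operatorname{Hom}(\Gamma,\mathbb C^*).$$
The torus $\mathbb T$ has characters $X_\gamma$ and an invariant symplectic form $\varpi_0$, and the periods of the Hitchin system give $Z:\Gamma\to\mathbb C$. A *chart at $b$* is a symplectic isomorphism between a neighborhood of infinity in $M_B$, in the direction $b$, and one in $\mathbb T$, with $\log|X_\gamma|\sim2\operatorname{Re}Z_\gamma$ (Definition 4.1). The *phase* of $\delta\in\Gamma$ with $Z_\delta\ne0$ is $\arg(-Z_\delta)$. An angle is *generic* if it is not a phase. Fix a norm on $\Gamma$.

In this article we prove:

**Theorem 1.1.** *Let $b\in B^\circ$.*

1. *For each generic $\alpha$ there is a chart $X^\alpha$ valid in all the directions $e^{-i\theta}b$ with $|\theta-\alpha|<\pi/2$. It is unique up to a constant factor in $\mathbb T$. These factors can be chosen so that, for $x\in T_b$, the function $e^{-Z_\gamma/\zeta}X^\alpha_\gamma(\Phi_\zeta x)$ has a nonzero limit independent of $\alpha$ as $\zeta\to0$ in closed subsectors of this half plane.*
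2. *For generic $\alpha<\alpha'<\alpha+\pi$ we then have $X^{\alpha'}=A_{\alpha,\alpha'}\circ X^\alpha$, where $A_{\alpha,\alpha'}$ is a symplectomorphism*
$$X_\gamma\longmapsto X_\gamma\exp\Big(\sum_\delta u_\delta(\gamma)X_\delta\Big)$$
*and the sum is over $\delta$ with phase in $(\alpha,\alpha')$.*
3. *There are $c,C>0$, locally uniform in $b$, such that whenever $\alpha'-\alpha\le\pi/4$ and $u_\delta\neq0$, we have $|Z_\delta|\ge c|\delta|$ and $|u_\delta|\le C^{|\delta|}$.*
4. *Each coefficient $u_\delta$ is locally constant on the set of generic triples $(b,\alpha,\alpha')$.*

Formally, $A_{\alpha,\alpha'}$ is an ordered product over rays of the time one flows of Hamiltonians $\sum a(\delta)X_\delta$. The numbers $a(\delta)$ are stability data in the sense of [KS1]. Part (4) is the wall crossing formula. Part (3) is the support property, together with the convergence predicted in [KS3].

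By [DP], $\Gamma$ is also the first homology of the Hitchin fiber for the Langlands dual group. So $\mathbb T$ is the space of rank one local systems on that fiber, and Theorem 1.1 glues the character variety near infinity out of these spaces. This is the first prediction. The second is the following.

**Theorem 1.2.** *Let $b_0\in B^\circ$. Cut the circle at generic angles $\alpha_1<\dots<\alpha_n$ with gaps at most $\pi/4$. Write $A_{\alpha_k,\alpha_{k+1}}$ as $X_\gamma\mapsto X_\gamma\exp u^k_\gamma(X)$, and let $\ell_k$ be the ray bisecting $(\alpha_k,\alpha_{k+1})$. For a suitable constant factor, a small neighborhood $U$ of $b_0$, and large $R_0$, the following hold over $\mathcal U=\{Rb:b\in U,\ R>R_0\}$.*

1. *There is a diffeomorphism $(h,\vartheta):h^{-1}(\mathcal U)\to\mathcal U\times\operatorname{Hom}(\Gamma,\mathbb R/2\pi\mathbb Z)$.*
2. *Put $X(\zeta)=X^{\alpha_k}(\Phi_\zeta x)$ for $\zeta$ between $\ell_{k-1}$ and $\ell_k$. Then*
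$$\log X_\gamma(\zeta)=\frac{Z_\gamma}{\zeta}+i\vartheta_\gamma+\zeta\bar Z_\gamma+\frac1{4\pi i}\sum_k\int_{\ell_k}\frac{d\zeta'}{\zeta'}\,\frac{\zeta'+\zeta}{\zeta'-\zeta}\;u^k_\gamma\big(X(\zeta')\big),\tag{1.1}$$
*with boundary values taken on the clockwise side. Iterating this equation, starting from its first three terms, converges to $X(\zeta)$.*
3. *Hitchin's hyperkähler structure is given by $\zeta^{-1}\Omega+\omega-\zeta\bar\Omega=X(\zeta)^*\varpi_0$.*

Omitting the integrals gives the semiflat structure. So we also obtain the rate of decay predicted in [GMN1].

**Corollary 1.3.** *Let $\mu<\min\{|Z_\delta(b_0)|:a(\delta)\neq0\}$. For $U$ small, the Hitchin and semiflat structures over $RU$ differ by $O(e^{-2\mu R})$ in the coordinates $(h,\vartheta)$.*

In the appendix we rewrite (1.1) as a sum over charges, and draw a consequence for exact WKB analysis in arbitrary rank.

The proof uses no spectral networks, and no analysis at the branch points. First we show that the rotation vector field on $M$ is asymptotically orthogonal to the Hitchin fibers, which confines the twistor lines (Section 3). Next we solve the Cauchy–Riemann equations of the twistor family in formal series at $\zeta=0$, and correct the solution by $L^2$ estimates (Section 4). The resulting charts are rigid enough that the rest is Stokes theory (Sections 5 and 6).

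Three ideas are borrowed. The dictionary between stability data and glued toric charts is from [KS2, KS3]. The factorization in Section 5 is modeled on the classical theory of Stokes cocycles [LR]. The passage from jumps and asymptotics to (1.1) is the argument of [GMN1].

**Remark 1.4.** The numbers $a(\delta)$ are defined here by the charts. They are expected to be rational, to come from integer BPS invariants, and to count spectral networks or holomorphic disks. We do not prove these statements, and we say nothing about Fukaya categories or singular Hitchin fibers. The proofs apply unchanged to Higgs bundles equivariant under a finite group, over any locus where (c) below holds. This includes the twisted $GL_n$ character varieties, and Painlevé VI with generic monodromy of finite order. Irregular singularities are not covered.

## 2. Recollections on Hitchin systems

From now on $M$ is the manifold of stable Higgs bundles whose only automorphisms are central, of a fixed topological type with vanishing rational Chern classes. Its complex dimension is $d=2m$, and $M_B$ denotes the corresponding open subset of the character variety. We use the following facts; see [Hi, Fu, Si1, Si2] for (a) and (b), and [Fa, DP] for (c).

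**(a) The twistor family.** The manifold $M$ is a hyperkähler quotient of the affine space of pairs $(A,\varphi)$. Its complex structures $J_\zeta$ have $J_0=I$, that of Higgs bundles. For $r>0$,
$$J_r=\frac{1-r^2}{1+r^2}\,I+\frac{2r}{1+r^2}\,J_1 .$$
On the affine space, $J_1$ exchanges variations of $A$ with variations of $\varphi$. For $\zeta\ne0$ the map $\Phi_\zeta$ is a biholomorphism $(M,J_\zeta)\to M_B$, depending holomorphically on $\zeta$. We normalize the forms so that
$$\Phi_\zeta^*\varpi=\zeta^{-1}\Omega+\omega-\zeta\bar\Omega .$$

**(b) Symmetries.** Scaling $\varphi$ gives an $I$-holomorphic action of $\mathbb C^*$, for which $\Omega$ has weight one. The map $h$ is equivariant, and we write $sb$ for the weighted action on $B$. Fix a smooth positive function $|b|$ on $B\setminus0$ with $|sb|=|s||b|$. The generator $V$ of the circle action is Hamiltonian for $\omega$, and $-IV$ generates the action of $\mathbb R_{>0}$. We have
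$$\Phi_{e^{i\theta}\zeta}(e^{i\theta}x)=\Phi_\zeta(x),\qquad \Phi_{-1/\bar\zeta}=\sigma\circ\Phi_\zeta ,$$
where $\sigma$ is the antiholomorphic involution of $M_B$ given by the compact real form.

**(c) The fibration.** Over $B^\circ$, the map $h$ is a proper submersion whose fibers are connected complex Lagrangian tori. The Higgs fields in these fibers are regular semisimple outside a finite subset of $C$.

The form $\lambda=\iota_{-IV}\Omega$ is a holomorphic primitive of $\Omega$. Regard $c\in H_1(T_b,\mathbb R)$ as a constant vector field on $T_b$. Then $c\mapsto\iota_c[\omega]$ is an isomorphism onto $\Gamma_{\mathbb R}$, and we define
$$Z_\gamma=-2\pi i\oint_c\lambda,\qquad\gamma=\iota_c[\omega].$$
Then $Z(sb)=sZ(b)$, where $\Gamma$ is transported by the $\mathbb C^*$ action. Differentiating the period gives
$$d(Z_\gamma\circ h)=2\pi i\,\iota_c\Omega.\tag{2.1}$$
Thus $\gamma\mapsto dZ_\gamma$ is a real isomorphism $\Gamma_{\mathbb R}\to T_b^*B$, and $\operatorname{Re}Z$ is a local diffeomorphism to $\Gamma_{\mathbb R}^\vee$. By homogeneity, $\xi_b:=\operatorname{Re}Z(b)$ is nonzero.

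Finally, $\varpi_0$ is the image of $[\omega]\in\Lambda^2\Gamma_{\mathbb R}$ under $\gamma\mapsto d\log X_\gamma/2\pi i$. We write its Poisson bracket as $\{X_\delta,X_\gamma\}=\langle\delta,\gamma\rangle X_{\delta+\gamma}$.

## 3. Twistor lines at infinity

**Lemma 3.1.** *Let $Q\subset B^\circ$ be compact. Let $\epsilon(R)$ be the supremum, over $x\in h^{-1}(RQ)$, of the norm of the image of $J_1V_x$ under the derivative of $R^{-1}h$. Then $\epsilon(R)\to0$ as $R\to\infty$.*

*Proof.* Consider a sequence of solutions of Hitchin's equations with $R\to\infty$ and $R^{-1}h(x)\to b\in Q$. We use the Bochner inequality (see [Si1, §2])
$$\Delta|\varphi|^2\ge c\,|[\varphi,\varphi^*]|^2-C|\varphi|^2 .$$
At a maximum of $|\varphi|$ it gives $|[\varphi,\varphi^*]|\le C|\varphi|$. If $\sup|\varphi|/R$ were unbounded, then $\varphi/|\varphi|$ at these points would subconverge to a normal nilpotent element of norm one, which is impossible. So $\sup|\varphi|=O(R)$. Integrating the inequality now shows that $R^{-2}[\varphi,\varphi^*]\to0$ in $L^2$. We may assume this holds almost everywhere.

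Let $\pi_\varphi$ be the pointwise orthogonal projection onto $[\varphi,\mathfrak g]$. It is continuous in $\varphi$ at regular elements, and $\pi_\varphi\varphi=0$ when $\varphi$ is normal. At almost every point of $C$, every limit of $\varphi/R$ is normal and regular. By dominated convergence, $\|\pi_\varphi\varphi\|_{L^2}=o(R)$.

The horizontal representative of $V$ is $(0,i\varphi)-Ds$. Here $Ds=(d_As,[\varphi,s])$ is the orthogonal projection of $(0,i\varphi)$ to the unitary gauge orbit. Hence
$$\|Ds\|^2=\operatorname{Re}\langle i\varphi,[\varphi,s]\rangle\le\|\pi_\varphi\varphi\|\,\|Ds\|,$$
and $\|Ds\|=o(R)$. By (a), the Higgs component $\dot\varphi$ of $J_1V$ has the same norm as $d_As$, so it is $o(R)$ in $L^2$. For an invariant polynomial $p$ of degree $j$, the holomorphic differential $dp_\varphi(\dot\varphi)$ therefore has $L^1$ norm $o(R^j)$. These differentials are the components of $dh(J_1V)$, and they lie in a finite dimensional space. ∎

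Put $t(r)=(r+r^{-1})/2$.

**Lemma 3.2.** *Fix a compact $Q\subset B^\circ$ and $K\ge1$. Suppose $b\in Q$, $t(r_0)\le KT$, and $h(x)=(T/t(r_0))\,b$. For $T$ large there is a path $x(r)$, defined on the interval $\{t(r)\le KT\}$, with $x(r_0)=x$ and*
$$\Phi_r(x(r))=\Phi_{r_0}(x),\qquad \frac{t(r)}{T}\,h(x(r))=b+o(1).$$
*The error tends to zero as $T\to\infty$, uniformly in $b,x,r_0,r$.*

*Proof.* Let $F$ be a local holomorphic function on $M_B$. By (b), $F\circ\Phi_\zeta$ is killed by $i\zeta\partial_\zeta+V$. It is also $J_\zeta$-holomorphic. Hence the vector field
$$W=r\partial_r-J_rV$$
on $M\times\mathbb R_{>0}$ is tangent to the fibers of $(x,r)\mapsto\Phi_r(x)$. Let $x(r)$ be its flow line, so that
$$r\frac{dx}{dr}=\frac{1-r^2}{1+r^2}\,(-IV)-\frac{2r}{1+r^2}\,J_1V .$$
The first term scales $h$ at the rate $-r\,t'/t$. So it does not move $\beta(r)=(t(r)/T)\,h(x(r))$.

Apply Lemma 3.1 to a compact neighborhood $Q'\subset B^\circ$ of $Q$. While $\beta$ stays in $Q'$, the length of the path $\beta$ is at most
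$$\int_{t(r)\le KT}\epsilon\big(T/t(r)\big)\,\frac{2\,dr}{1+r^2}.$$
The function $\epsilon$ is bounded on $[1/K,\infty)$, so this tends to zero by dominated convergence. Thus $\beta$ does stay in $Q'$. Since $h$ is proper there, the flow line exists on the whole interval. ∎

## 4. Toric charts on the B-side

A *neighborhood of infinity at $b$* is a subset of $M_B=M$ containing $h^{-1}(Rb')$ for all large $R$ and all $b'$ near $b$. Using $\operatorname{Log}=\log|\cdot|:\mathbb T\to\Gamma^\vee_{\mathbb R}$ in place of $h$, we define neighborhoods of infinity at $\xi\neq0$ in $\mathbb T$.

**Definition 4.1.** A *chart at $b$* is a germ of biholomorphism $X$ from a neighborhood of infinity at $b$ to one at $\xi_b$, such that
$$[d\log X_\gamma]=2\pi i\gamma,\qquad\log|X_\gamma|=2\operatorname{Re}Z_\gamma\circ h+o(|h|),\qquad X^*\varpi_0=\varpi .$$

A chart at $b$ is also a chart at all nearby points. A chart *valid along an arc* of directions is a compatible family of such germs.

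Call a series $\sum_{\delta\ne0}f_\delta X_\delta$ *small at $\xi$* if there are $c,C>0$ such that
$$\xi(\delta)\le-c|\delta|\quad\text{and}\quad|f_\delta|\le C^{|\delta|}\qquad\text{whenever }f_\delta\neq0 .$$
We call $c$ its *margin*. Such a series converges on a neighborhood of infinity at $\xi$, and decays exponentially there. A *small map* is a map $X_\gamma\mapsto X_\gamma e^{u_\gamma}$ preserving $\varpi_0$, with $u_\gamma$ small and additive in $\gamma$.

**Lemma 4.2.** *A holomorphic function near infinity at $\xi$, whose real part grows at most polynomially in $\operatorname{Log}$, is a constant plus a small series. Consequently two charts at $b$ differ by a constant factor and a small map.*

*Proof.* By interior estimates, the logarithmic derivatives of $f=\sum f_\delta X_\delta$ grow polynomially. Cauchy's inequality then bounds $|f_\delta|e^{\xi'(\delta)}$, for $\delta\ne0$, by a polynomial in $\xi'$, for all large $\xi'$ in an open cone around $\xi$. So $f_\delta\neq0$ forces $\delta$ to be nonpositive on this cone, which gives the margin. Evaluating at one $\xi'$ gives the bound on $f_\delta$. For the last assertion, $\log(X'_\gamma/X_\gamma)$ is single valued, and its real part grows at most linearly. ∎

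### 4.1. Formal coordinates

By (a), the $(0,1)$ vectors of $J_\zeta$ are the vectors $v+\zeta\nu(v)$. Here $v\in T^{0,1}_I$, and $\nu(v)\in T_I^{1,0}$ is defined by $\iota_{\nu(v)}\Omega=-\iota_v\omega$. So a function is $J_\zeta$-holomorphic exactly when it is killed by $\bar\partial+\zeta P$, where $(Pf)(v)=\partial f(\nu v)$.

Extend $P$ to the odd derivation of $(0,*)$ forms which kills each $d\bar z_j$ in holomorphic coordinates. Integrability of all the $J_\zeta$ says that
$$P\bar\partial+\bar\partial P=0,\qquad P^2=0 .$$
If $f$ is holomorphic and $\iota_H\Omega=df$ with $H$ of type $(1,0)$, then
$$Pf=-\iota_H\omega.\tag{4.1}$$

**Proposition 4.3.** *Let $U\subset B^\circ$ be open and simply connected. On $h^{-1}(U)$ there is a formal solution of $(\bar\partial+\zeta P)Y_\gamma=0$, additive in $\gamma$, of the form*
$$Y_\gamma=\zeta^{-1}Z_\gamma+Y_{0,\gamma}+\zeta Y_{1,\gamma}+\cdots .$$
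*Here $Y_{0,\gamma}$ is multivalued with $[dY_{0,\gamma}]=2\pi i\gamma$, the other coefficients are smooth functions, and $(i\zeta\partial_\zeta+V)Y_\gamma=0$. This solution is unique up to adding a constant to $Y_0$.*

*Proof.* By the uniqueness assertion we may assume that $U$ is a polydisk. We fix $\gamma$ in a basis and drop it from the notation.

The Dolbeault cohomology algebra of $h^{-1}(U)$ is the algebra of sections of $\Lambda^\bullet R^1h_*\mathcal O$ on $U$. The operator $P$ induces a differential on it, which is a derivation. By (4.1) and the positivity of $\omega$ on the fibers, $df\mapsto[Pf]$ is an isomorphism $\Omega^1_U\to R^1h_*\mathcal O$. So the induced complex is the holomorphic de Rham complex of $U$. It is exact in degree one, and its kernel in degree zero consists of the constants.

We must solve $\bar\partial Y_{k+1}=-PY_k$. By (2.1) and (4.1), the class of $-PZ$ on each fiber is the $(0,1)$ part of $2\pi i\gamma$. So $Y_0$ exists. Suppose $Y_k$ has been found. Then $PY_k$ is a single valued form killed by both $\bar\partial$ and $P$. By exactness, $[PY_k]=[Pf]$ for a holomorphic function $f$ on $U$. Replacing $Y_k$ by $Y_k-f$ preserves the previous equation and makes the next one solvable.

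Any single valued formal Laurent solution has constant coefficients. Indeed, the first nonconstant coefficient $f$ would be holomorphic with $[Pf]=0$. This gives uniqueness up to constants.

The operator $i\zeta\partial_\zeta+V$ commutes with $\bar\partial+\zeta P$, so $(i\zeta\partial_\zeta+V)Y$ has constant coefficients. The coefficient of $\zeta^{-1}$ vanishes by homogeneity of $Z$. Those of positive degree are removed by a unique change of the constants in $Y_k$. It remains to show that the constant $V(Y_0)$ is zero.

Split $V=V^v+V^h$ into its parts tangent and orthogonal to the fibers, and integrate over a fiber $T$ against $\omega^m$. There are three terms.

- The form $\iota_{V^v}\omega$ is exact on $T$ by (b), and $dY_0$ is closed. So $dY_0(V^v)$ integrates to zero.
- By (4.1), $\bar\partial Y_0$ is the contraction of $\omega$ with a vertical vector. So $\bar\partial Y_0(V^h)=0$.
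- The orthogonal distribution is $J_1TT$, which is also $\Omega$-Lagrangian. So $(V^h)^{1,0}=\nu(v)$ with $v$ vertical, and $\eta=-\iota_v\omega|_T=\iota_V\Omega|_T$ is a holomorphic one-form. The integral of $\partial Y_0(V^h)=(PY_0)(v)$ is therefore a multiple of $\int_T\bar\partial Y_1\wedge\eta\wedge\omega^{m-1}$, which vanishes by Stokes' theorem. ∎

We fix $Y_0$ near $T_b$. It extends invariantly along circle orbits.

### 4.2. Holomorphic coordinates

**Proposition 4.4.** *There is a chart $X$ at $b$ such that*
$$\log X_\gamma(\Phi_rx)=r^{-1}Z_\gamma(h(x))+Y_{0,\gamma}(x)+o(1)\qquad(r\to0),\tag{4.2}$$
*locally uniformly for $x$ over a conical neighborhood of $b$.*

We call such a chart *normalized*. By Lemma 4.2, normalized charts differ by small maps, and every chart is a constant multiple of a normalized one.

*Proof.* Assume $|b|=1$. Let $U$ be a thin open cone around $b$, so that $\operatorname{Im}Z=\tau(\operatorname{Re}Z)$ on $U$ for a smooth map $\tau$ which is homogeneous of degree one. Consider the slice
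$$S=\{(x,r):h(x)\in U,\ |h(x)|=1,\ 0<r<r_0\}.$$
Let $Y$ denote the series of Proposition 4.3 at $\zeta=r$, truncated after a large order $N$.

*Step 1: $S$ is a neighborhood of infinity.* The field $W$ of Lemma 3.2 satisfies $W(|h|)=1+O(r)$ along $S$. So $(x,r)\mapsto\Phi_r(x)$ is a local diffeomorphism $S\to M_B$. By Lemma 3.2, the image point $y$ has
$$h(y)=t(r)\,(h(x)+o(1)).\tag{4.3}$$
Running that lemma from $r=1$ shows that the image is a neighborhood of infinity at $b$.

Two points of $S$ with the same image lie on one flow line of $W$, because $\Phi_1$ is injective. By (4.3) their values of $r$ are comparable. The function $|h|$ is strictly monotone on the segment between them, so they coincide. We regard $S$ as an open subset of $M_B$, with complex structure $J$.

*Step 2: $e^Y$ gives smooth coordinates.* Let $L=dZ(T_bB)$, a complex subspace of $\Gamma^\vee_{\mathbb C}$ (here $T_bB$ is the tangent space). The map $w\mapsto\operatorname{Im}w-d\tau(\operatorname{Re}w)$ identifies $\Gamma^\vee_{\mathbb C}/L$ with $\Gamma^\vee_{\mathbb R}$. Along the fiber over $b$, the form $\bar\partial Y_0=-PZ$ takes values in $L$. Hence $Y_0$ induces a holomorphic map from this fiber to $\Gamma_{\mathbb C}^\vee/(L+2\pi i\Gamma^\vee)$. It is an isomorphism on $H_1$, so it is an isomorphism of complex tori.

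Put $\xi=\operatorname{Re}Y$. The map
$$(x,r)\longmapsto\big(\xi/|\xi|,\ 1/|\xi|,\ \operatorname{Im}Y-\tau(\xi)\bmod2\pi\Gamma^\vee\big)$$
extends smoothly to $r=0$, where its last component is $\operatorname{Im}Y_0-d\tau(\operatorname{Re}Y_0)$. By the previous paragraph, it is a diffeomorphism of manifolds with boundary near the fiber over $b$.

After shrinking $S$, we conclude that $e^Y$ is a diffeomorphism onto a neighborhood of infinity at $\xi_b$, with $|\xi|$ comparable to $1/r$. Passing between the coordinates $(x,r)$ and the flat coordinates $Y$ costs only powers of $|\xi|$, with exponents independent of $N$.

*Step 3: they are almost holomorphic.* We have $(\bar\partial+rP)Y=r^{N+1}PY_N$ and $r\partial_rY=iVY$. So both $dY\circ J_r-i\,dY$ and $W(Y)$ are $r^{N+1}$ times expressions which are smooth up to $r=0$. The structure $J$ is obtained from $J_r$ by projecting to $TS$ along $W$. Therefore, in the flat coordinates,
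$$J-J_{\rm flat}=O(|\xi|^{-N'})$$
with any fixed number of derivatives. Here $N'\to\infty$ as $N\to\infty$. The coefficients of $\varpi$, and the ratio of $|\varpi^m|^2$ to the flat volume and its inverse, grow at most polynomially.

*Step 4: the correction.* Choose independent linear forms $l_1,\dots,l_d$ which are positive at $\xi_b$ and cut out a sufficiently thin cone. Put
$$\rho=\sum_j1/l_j(\xi),\qquad\psi=-k\sum_j\log l_j(\xi),\qquad D=\{l_j>0,\ \rho<\varepsilon\}.$$
On $D$, the functions $\rho$ and $\psi$ have bounded first and second derivatives, and their Hessians in $\xi$ are at least $c|\xi|^{-3}$. For $N$ large and $\varepsilon$ small, Step 3 shows that both are strictly $J$-plurisubharmonic, with Levi form at least $c'|\xi|^{-3}$. Likewise $|\xi|^2-\log(\varepsilon-\rho)$ is a strictly plurisubharmonic exhaustion. So $(D,J)$ is Stein.

Apply the $L^2$ estimate for $(d,1)$ forms [De] to $\bar\partial_JY\wedge\varpi^m$. We obtain a single valued $u$ with $\bar\partial_Ju=\bar\partial_JY$ and
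$$\int_D|u|^2e^{-\psi}|\varpi^m|^2\le C\int_D|\bar\partial_JY|^2_{dd^c\psi}\,e^{-\psi}|\varpi^m|^2 .$$
The right side is finite if $N$ is large compared with $k$. On a smaller cone, $e^{-\psi}\ge c|\xi|^{kd}$. For $k$ large, interior elliptic estimates on flat unit balls give $|u|+|du|=O(|\xi|^{-1})$ on that cone. Thus $X=e^{Y-u}$ is a biholomorphism between neighborhoods of infinity. It has the first two properties in Definition 4.1, by construction and (4.3).

It satisfies (4.2) on $S$. A general $(x,r)$ flows to $S$ along $W$ in bounded time, during which $Y$ changes by $O(r^{N+1})$. So (4.2) holds in general.

*Step 5: the symplectic form.* By Lemma 4.2, the coefficients of $\varpi$ in the basis $d\log X$ are constants plus small series. The constant part is determined by the cohomology class of $\varpi$. This class is $[\omega]$, since $\Omega$ is exact. So the constant part is $\varpi_0$.

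Each remaining term $X_\delta\eta_\delta$ is closed, with primitive $X_\delta\,\iota_{\xi_b}\eta_\delta/\xi_b(\delta)$. Hence $\varpi-\varpi_0$ has a small primitive. Moser's argument, applied to the segment from $\varpi_0$ to $\varpi$, gives an exponentially small holomorphic change of $X$ after which $X^*\varpi_0=\varpi$. ∎

## 5. Wall crossing

The *support* of a small map is the set of $\delta$ appearing in its series $u$.

**Lemma 5.1.** *Let $\Sigma$ be a convex cone on which $\xi(\delta)\le-c|\delta|$. The small maps supported in $\Sigma$ form a group. Let $q$ be a real linear form which vanishes at no nonzero lattice point of $\Sigma$. Then each element of the group factors as $g=g_+\circ g_-$, with $g_\pm$ supported in $\Sigma\cap\{\pm q>0\}$.*

*The coefficient bounds for products, inverses and factors depend only on $c$, $|\xi|$ and the bounds for the inputs. The coefficient at $\delta$ depends only on the input coefficients, and on the signs of $q$, at points $\delta'\in\Sigma$ with $|\delta'|\le|\xi||\delta|/c$.*

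*Proof.* Use the Banach algebra of series supported in $\Sigma$, with norm $\sum|f_\delta|e^{s\xi(\delta)}$. Write $g=Xe^u$. On the unit ball, the map $v\mapsto u(Xe^v)$ and its Lipschitz constant are both bounded by $\sum_\delta C_1^{|\delta|}e^{-sc|\delta|}$. This is as small as we like for large $s$.

The composite of $g$ with $Xe^v$ is $X\exp(v+u(Xe^v))$, which handles products. The inverse is found by solving $v=-u(Xe^v)$.

Let $\Pi$ be the projection onto the terms with $q<0$. It has norm at most one, so $v=-\Pi\,u(Xe^v)$ has a solution by the contraction principle. Set $g_-=(Xe^v)^{-1}$ and $g_+=g\circ g_-^{-1}$. Then $g_+^*\varpi_0-\varpi_0=(g_-^{-1})^*\varpi_0-\varpi_0$. The two sides have disjoint supports, so both vanish.

Finally, a summand $\delta'\in\Sigma$ of $\delta$ satisfies $c|\delta'|\le|\xi(\delta')|\le|\xi(\delta)|$. ∎

**Proof of Theorem 1.1.** We refer to the direction $e^{-i\theta}b$ simply as $\theta$. All charts below are normalized. Since $\Phi_{re^{i\theta}}(x)=\Phi_r(e^{-i\theta}x)$, equation (4.2) in the direction $\theta$ reads
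$$\log X_\gamma(\Phi_\zeta x)=Z_\gamma/\zeta+Y_{0,\gamma}(x)+o(1).\tag{5.1}$$
By Proposition 4.4, we can cut the circle into finitely many closed arcs, each carrying a chart. The charts on adjacent arcs differ by a small map at their common endpoint.

Fix a generic $\alpha$ and write $-e^{-i\alpha}Z_\delta=p+iq$. The margin condition in the direction $\alpha+s$ is
$$p\cos s+q\sin s\ge c|\delta| .$$
It excludes $Z_\delta=0$, and hence $q=0$. Call a small map *positive* or *negative* if $q$ has that sign on its support. For $0\le s<\pi/2$ we have two elementary observations.

- (i) A negative map which is small at $\alpha+s$ is small at $\alpha+s'$ for $0\le s'\le s$, with the same margin.
- (ii) A positive map which is small at $\alpha+s$ is small at $\alpha+s'$ for $s\le s'<\pi/2$, with margin $c\cos s'$.

For $s\le0$, the same holds with the roles of positive and negative exchanged.

*Existence.* Go through the endpoints in $(\alpha,\alpha+\pi/2)$ in decreasing order. At each one, write the outer chart as $g$ applied to the inner chart, and factor $g=g_+g_-$. Replace the inner chart by its composite with $g_-$. By (i), this is a chart on the part of its arc lying to the right of $\alpha$.

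After finitely many steps, all transitions to the right of $\alpha$ are positive. In the same way, we make all transitions to the left of $\alpha$ negative. At $\alpha$ itself, the resulting right and left charts satisfy $X^{\rm r}=g_+g_-X^{\rm l}$. Define
$$X^\alpha=g_-X^{\rm l}=g_+^{-1}X^{\rm r}.$$
On each arc to the right, $X^\alpha$ continues as the chart of that arc composed with finitely many positive maps. By (ii), these remain small up to, but not including, $\alpha+\pi/2$. The left side is the same. So $X^\alpha$ is valid on the open half circle, and (5.1) gives the limit asserted in (1).

*Uniqueness, and (2).* Suppose two normalized charts are valid along an interval of directions. They differ by a single Laurent series which is small in each of these directions. So every $\delta$ in its support has phase within $\pi/2$ of every point of the interval.

For the interval $(\alpha-\pi/2,\alpha+\pi/2)$, this forces the phase to be $\alpha$, and the support is empty. For the interval $(\alpha'-\pi/2,\alpha+\pi/2)$, it forces the phase to lie in $[\alpha,\alpha']$. This proves (1) and (2).

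*Parts (3) and (4).* The original charts and transitions serve for all $b'$ near $b$, with a common margin and a common coefficient bound. Let $\alpha'-\alpha\le\pi/4$. In the direction $\alpha'$, the map $A_{\alpha,\alpha'}$ is obtained from these transitions by a bounded number of products, inverses and factorizations. By (i) and (ii), the margins remain bounded below, independently of $\alpha$, $\alpha'$ and $b'$. Lemma 5.1 then gives (3).

For (4), choose the endpoints of the arcs away from $\alpha,\alpha'$ and their translates by $\pm\pi/2$. The same sequence of operations then applies to all nearby generic triples. By Lemma 5.1, a given coefficient depends only on finitely many signs of $\operatorname{Im}(e^{-i\alpha}Z_\delta)$ and $\operatorname{Im}(e^{-i\alpha'}Z_\delta)$, with $Z_\delta\ne0$. These signs are locally constant at a generic triple. Wider sectors are handled by composing narrow ones. ∎

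## 6. The metric on the A-side

We now prove Theorem 1.2. The charts $X^{\alpha_k}$ are those attached to $b_0$. On closed subsectors, they remain normalized charts for all $b$ near $b_0$.

### 6.1. Reality

On $M$, the involution $\sigma$ is $x\mapsto e^{i\pi}x$, by (b). By (a) and (b), $\sigma^*\varpi=\bar\varpi$. So if $X$ is a chart in the direction $\theta$, then $\overline{X_{-\gamma}\circ\sigma}$ satisfies Definition 4.1 in the direction $\theta+\pi$. By uniqueness,
$$\overline{X^\alpha_{-\gamma}\circ\sigma}=\kappa_\gamma X_\gamma^{\alpha+\pi}$$
for some $\kappa\in\mathbb T$. This constant is independent of $\alpha$, because the $A_{\alpha,\alpha'}$ are small. After adding a real constant to $Y_0$, we may assume $|\kappa_\gamma|=1$.

Apply (5.1) at $-1/\bar\zeta$. As $\zeta\to\infty$ in a closed subsector of the half plane around $\alpha$, we find
$$e^{-\zeta\bar Z_\gamma}X_\gamma^\alpha(\Phi_\zeta x)\longrightarrow\kappa_\gamma\,e^{-\overline{Y_{0,\gamma}(x)}}.\tag{6.1}$$

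### 6.2. The integral equation

Let $h(x)=Rb$ with $b\in U$, and write $\zeta=re^{i\theta}$. Lemma 3.2, with $T=R\,t(r)$, shows that $\Phi_\zeta(x)$ lies over
$$R\,t(r)\,(e^{-i\theta}b+o(1))$$
as $R\to\infty$. The error is uniform over all $\zeta\in\mathbb C^*$. So for $R>R_0$, the function $X^{\alpha_k}(\Phi_\zeta x)$ is defined and holomorphic on the whole sector $\alpha_{k-1}\le\theta\le\alpha_{k+1}$. There it satisfies
$$\operatorname{Log}X^{\alpha_k}(\Phi_\zeta x)=R(r+r^{-1})\big(\operatorname{Re}(e^{-i\theta}Z(b))+o(1)\big).\tag{6.2}$$
Put
$$f^k(\zeta)=\log X^{\alpha_k}(\Phi_\zeta x)-Z/\zeta-\zeta\bar Z,$$
with the branch which tends to $Y_0(x)$ at $\zeta=0$. By (6.1), $f^k$ also has a limit at infinity. On the sector $\alpha_k\le\theta\le\alpha_{k+1}$ we have
$$f^{k+1}-f^k=u^k\big(X^{\alpha_k}(\Phi_\zeta x)\big).$$
By (6.2) and Theorem 1.1(3), the right side is $O(e^{-c'R(r+1/r)})$ for some $c'>0$.

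Let $f$ equal $f^k$ between $\ell_{k-1}$ and $\ell_k$. Let $\mathcal I(\zeta)$ be the integral term of (1.1). By the Plemelj formula, $\mathcal I$ has the same jumps as $f$. Rotating the contours slightly shows that $\mathcal I=O(e^{-2c'R})$ uniformly. Its limits at $0$ and $\infty$ are opposite.

So $f-\mathcal I$ is bounded and holomorphic on $\mathbb C^*$. It therefore equals the constant $(f(0)+f(\infty))/2$.

Now $f(\infty)-f(0)\to0$ as $R\to\infty$. By (6.1), its imaginary part is $\arg\kappa$ modulo $2\pi$. Hence $\kappa=1$ and $f(\infty)=-\overline{Y_0(x)}$. This proves (1.1), with $\vartheta=\operatorname{Im}Y_0$.

### 6.3. Solving the equation

Fix $(Rb,\vartheta)$. Consider tuples $w=(w^k)$ of bounded holomorphic functions on the sectors $\alpha_{k-1}<\theta<\alpha_{k+1}$, with $\|w\|_\infty\le1$. Substitute
$$X=\exp\big(Z/\zeta+i\vartheta+\zeta\bar Z+w^k\big)$$
into $u^k$. On $\alpha_k<\theta<\alpha_{k+1}$, the result and its derivative in $w$ are $O(e^{-c'R(r+1/r)})$.

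The integral term defines a new tuple. We continue it across each $\ell_k$ by the jump formula, and estimate it near $\ell_k$ by rotating the contour. This map on tuples has size and Lipschitz constant $O(e^{-2c'R})$. For large $R$ it is a contraction. Its fixed point depends smoothly on $(Rb,\vartheta)$, and by Section 6.2 it equals $f^k-i\vartheta$. This proves (2).

In particular, $X(1)$ is a smooth function of $(h,\vartheta)$. But $x\mapsto X(1)$ is a chart, hence an embedding. So $(h,\vartheta)$ is an injective local diffeomorphism. It is onto because the fibers of $h$ are compact and the target torus is connected. This proves (1). Part (3) is the pullback by $\Phi_\zeta$ of the identity $\varpi=(X^{\alpha_k})^*\varpi_0$. ∎

**Proof of Corollary 1.3.** The function $\vartheta$ does not depend on the angles $\alpha_k$, so we may take the gaps as small as we like. The support of $u^k$ lies in the semigroup generated by those $\delta$ which have $a(\delta)\ne0$ and phase in $(\alpha_k,\alpha_{k+1})$.

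For small gaps and small $U$, we may therefore take $c'>\mu$ in Section 6.3. Terms with large $|\delta|$ are controlled by Theorem 1.1(3). Differentiating the fixed point in $(b,\vartheta)$ costs only powers of $R$. Finally, the values of $X(\zeta)^*\varpi_0$ on $|\zeta|=1$ determine $\Omega$ and $\omega$. ∎

## Appendix A. The sum over charges, and exact WKB

Call $b$ *general* if any two elements of $\Gamma$ with the same phase are proportional. Since $\gamma\mapsto dZ_\gamma$ is injective on $\Gamma_{\mathbb R}$, almost every $b$ is general. For such $b$, the factor of $A_{\alpha,\alpha'}$ attached to a ray is
$$X_\gamma\mapsto X_\gamma\exp\sum a(\delta)\langle\delta,\gamma\rangle X_\delta,$$
with the sum over the $\delta$ having that phase. It fixes each of these $X_\delta$. Its coefficients are the limits of the coefficients $u_\delta$ for shrinking sectors. So Theorem 1.1(3) gives an exponential bound $|a(\delta)|\le C^{|\delta|}$.

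The following is the equation of [GMN1], with the logarithms there expanded in series.

**Proposition A.1.** *Let $b$ be general, $R$ large, and $h(x)=Rb$. For $\zeta$ of generic argument $\alpha$, put $X(\zeta)=X^\alpha(\Phi_\zeta x)$. Then*
$$\log X_\gamma(\zeta)=\frac{Z_\gamma}\zeta+i\vartheta_\gamma+\zeta\bar Z_\gamma+\frac1{4\pi i}\sum_\delta a(\delta)\langle\delta,\gamma\rangle\int_{-Z_\delta\mathbb R_{>0}}\frac{d\zeta'}{\zeta'}\frac{\zeta'+\zeta}{\zeta'-\zeta}\,X_\delta(\zeta'),$$
*where $X_\delta$ on its own ray is the common limit from the two sides. The sum converges absolutely.*

*Proof.* Each $X^\beta$ is obtained from one of finitely many fixed charts by a map obeying the uniform bounds of Theorem 1.1(3). So for a single $R_0$, all the functions $X^\beta(\Phi_\zeta x)$ are defined, and satisfy (6.2), on $|\arg\zeta-\beta|\le\pi/8$. Thus (1.1) holds for every sufficiently fine subdivision having $\alpha$ as a cut point.

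Each $\delta$ occurs in just one $u^k$. Rotate its contour away from $\zeta$ by a fixed angle. This bounds its contribution by $C^{|\delta|}e^{-cR|\delta|}$, independently of the subdivision. As the gaps tend to zero, the contribution tends to the displayed term. We conclude by dominated convergence. ∎

**Proposition A.2.** *Let $\nabla_\zeta$ be a holomorphic family of $\zeta$-connections near $\zeta=0$, specializing to a Higgs bundle over $b\in B^\circ$. Let $\rho_\zeta\in M_B$ be its monodromy. Then*
$$\log X^\alpha_\gamma(\rho_\zeta)-Z_\gamma(b)/\zeta$$
*has a Gevrey-1 asymptotic expansion as $\zeta\to0$ with $|\arg\zeta-\alpha|<\pi/2$, and this expansion is independent of $\alpha$. If $a(\delta)=0$ for all $\delta$ with phase near $\alpha$, then the function is the Borel sum of its expansion in the direction $\alpha$.*

*Proof.* The moduli space of $\zeta$-connections is the part of the twistor space lying over $\mathbb C$ [Si2]. So $\rho_\zeta=\Phi_\zeta(x(\zeta))$ with $x(\zeta)$ smooth. By (5.1), our functions are bounded on closed subsectors. They are holomorphic, and their differences on overlaps are exponentially small by Theorem 1.1(2).

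The Ramis–Sibuya theorem [LR] now gives the common Gevrey-1 expansion. Under the last hypothesis, $X^\beta=X^\alpha$ for generic $\beta$ near $\alpha$. The expansion then holds on a sector of opening greater than $\pi$, and Watson's theorem [LR] identifies the function with the Borel sum. ∎
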